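\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathbb F_2}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\re}{Re}

\title{The sharp order of $L_1$--$L_2$ selection\\ in bounded orthonormal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We delete $k\le n/2$ functions from an orthonormal system of $n$ functions bounded by $L$, and ask how close the $L_1$ and $L_2$ norms can be made on the span of the rest. We determine the worst-case answer up to absolute constants, for all $n$, $k$ and $L$. The upper bound sharpens those of Gu\'edon, Mendelson, Pajor and Tomczak-Jaegermann and of Burstein, Iosevich and Krause. The main contribution is the matching lower bound. In particular, the optimal distortion in Kashin's splitting of a bounded orthonormal system is of order $L\sqrt{\log n\log\log n}$, and the iterated logarithm in the Bourgain--Talagrand theorem cannot be removed, even for Hadamard matrices.
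\end{abstract}

\section{Introduction}

Let $(\varphi_i)_{i=1}^n$ be a real or complex orthonormal system on a probability space, with $\|\varphi_i\|_\infty\le L$. For $I\subset[n]$ let $E_I$ be the complex span of $(\varphi_i)_{i\in I}$. Its \emph{distortion} is
\[
\dist(E_I)=\sup_{0\ne f\in E_I}\|f\|_2/\|f\|_1 .
\]
Taking suprema over all such systems, define, for $1\le k<n$ and for even $n$ respectively,
\[
D(n,k,L)=\sup\min_{|I|\ge n-k}\dist(E_I),\qquad
D_{\rm split}(n,L)=\sup\min_{|I|=n/2}\max\{\dist(E_I),\dist(E_{I^c})\}.
\]
The letters $c,C$ denote positive absolute constants, and $\asymp$ means equality up to such constants.

\paragraph{Previous results.}
Put $\mu=L\sqrt{(n/k)\log(2k)}$. Bourgain (unpublished) and Talagrand \cite{T} found subsets of a small proportional size with distortion $O(\sqrt{\log n\log\log n})$ when $L$ is bounded. Gu\'edon, Mendelson, Pajor and Tomczak-Jaegermann \cite{GMPT} proved $D(n,k,L)\le C\mu\log^{5/2}(e+\mu)$, together with a splitting version. The best previous upper bounds are due to Burstein, Iosevich and Krause \cite{BIK}:
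\begin{equation}\label{eq:BIK}
D(n,k,L)\le C\mu\sqrt{\log(e+\mu)},\qquad
D_{\rm split}(n,L)\le CL\sqrt{\log n\,\log\big(e+L\sqrt{\log n}\big)} .
\end{equation}

The best previous lower bound known to us is Bourgain's, in the form due to Rodr\'{\i}guez-Piazza given in \cite[Appendix]{GMPT}. It uses the Walsh system and gives $D(n,k,1)\ge c\sqrt{(n/k)\log n}$ for $\sqrt n\le k\le n/2$. This leaves a gap of order $\sqrt{\log\log n}$ at $k=n/2$, which is left undecided in \cite{BIK}, and a gap of order $\sqrt{\log n}$ at $k=\sqrt n$. B\l asiok, Lopatto, Luh, Marcinek and Rao \cite{BLLMR} proved a stronger obstruction for \emph{random} subsets of the Walsh system, but it does not apply to the best subset.

\paragraph{New results.}

\begin{theorem}\label{thm:main}
Let $L\ge1$, $1\le k\le n/2$ and $\Lambda=\log\big(\frac{en}{k}\log(ek)\big)$. Then
\[
D(n,k,L)\asymp L\sqrt{\frac nk\,\Lambda\,\log\Big(1+\frac k\Lambda\Big)} .
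\]
The upper bound holds for all $1\le k<n$. For even $n\ge4$,
\[
D_{\rm split}(n,L)\asymp L\sqrt{\log n\,\log\log n}.
\]
\end{theorem}

These upper bounds imply \eqref{eq:BIK}, and improve it by unbounded factors in two regimes.
\begin{itemize}
\item They are linear in $L$. For $k=n/2$ and $L$ a power of $n$, the bound $L\log n$ becomes $L\sqrt{\log n\log\log n}$.
\item They are smaller for small $k$. For $L=1$ and $k\asymp\log n\log\log n$, \eqref{eq:BIK} gives only the trivial order $\sqrt n$, while the true order is $\sqrt{n\log\log\log n/\log\log n}$.
\end{itemize}
For bounded $L$ and $\log^2n\le k\le n/2$, the upper bound has the same order as \eqref{eq:BIK}, and what is new is its optimality. The heart of the lower bound is the following theorem.

\begin{theorem}\label{thm:had}
Let $0<\alpha<1$, and let $n$ be a power of two, sufficiently large in terms of $\alpha$. There is an orthonormal system of $n$ functions with values $\pm1$ on a uniform $n$-point space, that is, a Hadamard matrix, such that every $I$ with $|I|\ge\alpha n$ satisfies
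\[
\dist(E_I)\ge\frac{c}{\log(2/\alpha)}\sqrt{\log n\,\log\log n}.
\]
\end{theorem}

Our examples are randomly twisted Walsh systems. We do not decide whether the iterated logarithm is needed for systems of characters.

\paragraph{Idea of the construction.}
The sum of the Walsh functions over an affine subspace with $s$ points has $L_2/L_1$ ratio $\sqrt s$. In a subset of $\F^N$ of density $2^{-h}$, Bourgain's argument finds such a subspace with about $N/h$ points. Suppose that we start with a dense set and first use a subspace with $m$ points. The density falls to $2^{-h}$ with $h\asymp m$, so the total size is still about $N$.

However, signed sums over the $m$-point subspace localise to any one of $m$ disjoint events, and we put an independently permuted group structure on each event. Hypergraph containers show that in one of these structures a set of density $2^{-h}$ behaves like a set of density $2^{-O(h/m)}$. The total size becomes about $mN$, and we can take $m\asymp\log N$.

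Section \ref{sec:upper} proves the upper bounds. Sections \ref{sec:cont}--\ref{sec:had} prove Theorem \ref{thm:had}, and Section \ref{sec:all} completes the proof of Theorem \ref{thm:main}.

\section{The upper bounds}\label{sec:upper}

We use the multiscale mirror descent method of \cite{BIK,BIK2}, with two changes. Our potential is quadratic below height $L^2$ and entropic above it (compare \cite{GHS}), which removes $L$ from the logarithm. We also count the corrections as unordered multisets.

Let $E=E_{[n]}$, $\mathcal B=\{g\in E:\|g\|_1\le1\}$ and $c_i(g)=L^{-1}\int g\overline{\varphi_i}$. Then $|c_i(g)|\le1$ on $\mathcal B$, and $\sum_i|c_i(g)|^2=\|g\|_2^2/L^2$. In particular $\dist(E)\le L\sqrt n$. Define
\[
\psi(t)=\int_0^t\log(1+r/L^2)\,dr,\qquad \Psi(g)=\int\psi(|g|).
\]
For $g\in\mathcal B$, Jensen's inequality for the subprobability measure with density $|g|$ gives
\begin{equation}\label{eq:budget}
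0\le\Psi(g)\le\int|g|\log(1+|g|/L^2)\le\log(1+\|g\|_2^2/L^2).
\end{equation}
The function $z\mapsto\psi(|z|)$ is $C^2$ on $\mathbb C=\mathbb R^2$. The eigenvalues of its Hessian are $\psi''(|z|)$ and $\psi'(|z|)/|z|$, and both are at least $1/(|z|+L^2)$. For $g\in\mathcal B$ we have $\int L^{-2}|\varphi_i|^2(|g|+L^2)\le2$. So by Cauchy--Schwarz, for every $h\in E$ and every $i$,
\begin{equation}\label{eq:convex}
\Psi''(g)(h,h)\ge\int\frac{|h|^2}{|g|+L^2}\ge\frac12|c_i(h)|^2 .
\end{equation}

\begin{lemma}\label{lem:up}
Let $H,M\ge1$, and let $Z\subset[n]$ with $|Z|\le M$. Let $J$ be a random subset of $Z$ such that $\PP(A\cap J=\emptyset)\le2^{-|A|}$ for all $A\subset Z$. With probability at least $15/16$, every $f\in\mathcal B$ with $\Psi(f)\le H$ and $c_i(f)=0$ for all $i\in J$ satisfies
\[
\sum_{i\in Z}|c_i(f)|^2\le CH\log(2+M/H).
\]
\end{lemma}

\begin{proof}
For $\theta\in\mathbb C^n$, let $g_\theta$ maximise $\Phi_\theta(g)=\re\sum_i\overline{\theta_i}c_i(g)-\Psi(g)$ on $\mathcal B$. By \eqref{eq:convex},
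\[
\Phi_\theta(g)\le\Phi_\theta(g_\theta)-\tfrac14|c_i(g-g_\theta)|^2\qquad(g\in\mathcal B,\ i\in[n]).
\]
For $f\in\mathcal B$ put $\Delta_f(\theta)=\Phi_\theta(g_\theta)-\Phi_\theta(f)\ge0$, so that $\Delta_f(0)=\Psi(f)$. Since $|z|t-t^2/4\le|z|^2$, we get
\begin{equation}\label{eq:step}
\Delta_f(\theta+ze_i)\le\Delta_f(\theta)-\re\big(\bar z\,c_i(f-g_\theta)\big)+|z|^2\qquad(z\in\mathbb C).
\end{equation}

For $j\ge1$ and $u\ge0$, let $\Theta(j,u)$ be the set of sums of $u$ vectors of the form $2^{-j}\omega e_i$, with $\omega^4=1$ and $i\in Z$. Then $|\Theta(j,u)|\le e^{\phi(u)}$, where $\phi(u)=u\log(e(1+4M/u))$ is concave and increasing, with $\phi(0)=0$. Put
\[
A(j,\theta)=\{i\in Z:|c_i(g_\theta)|>4\cdot2^{-j}\}.
\]
By a union bound, with probability at least $1-\sum_{j\ge1,u\ge0}2^{-u-j-5}=15/16$, the following holds for all $j$, $u$ and $\theta\in\Theta(j,u)$:
\begin{equation}\label{eq:event}
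A(j,\theta)\cap J=\emptyset\quad\Longrightarrow\quad|A(j,\theta)|\le2\phi(u)+u+j+5 .
\end{equation}

Assume this, and let $f$ be as in the statement. Start from $\theta=0$ and run stages $j=1,2,\dots$. In stage $j$, as long as some $i\in Z$ has $|c_i(f-g_\theta)|>4\cdot2^{-j}$, choose a fourth root of unity $\omega$ with $\re(\bar\omega c_i(f-g_\theta))\ge2\cdot2^{-j}$, and add $2^{-j}\omega e_i$ to $\theta$. By \eqref{eq:step}, this lowers $\Delta_f$ by at least $4^{-j}$. So if stage $j$ has $t_j$ steps, then $\sum_jt_j4^{-j}\le H$.

The vector $\theta_j$ reached at the end of stage $j$ lies in $\Theta(j,u_j)$, where $u_j=\sum_{l\le j}2^{j-l}t_l$. Note that $\sum_j4^{-j}u_j\le2H$. By the stopping rule, $A(j,\theta_j)$ misses $J$ and contains every $i\in Z$ with $|c_i(f)|>8\cdot2^{-j}$. Group the indices according to the $j$ for which $8\cdot2^{-j}<|c_i(f)|\le16\cdot2^{-j}$. Then \eqref{eq:event}, followed by Jensen's inequality with weights $3\cdot4^{-j}$, gives
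\[
\sum_{i\in Z}|c_i(f)|^2\le256\sum_j4^{-j}|A(j,\theta_j)|\le C\Big(1+\sum_j4^{-j}\phi(u_j)\Big)\le C(1+\phi(6H)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:main}]
If $k\le\Lambda$, the bound $L\sqrt n$ suffices. Otherwise put
\[
s=A\frac nk\Lambda\log(2+k/\Lambda),\qquad H=\log(1+s),\qquad\delta=\frac k{2n},
\]
where $A$ is a large absolute constant. Since $s\le A\Lambda e^\Lambda$, we have $H\le(3+\log A)\Lambda$. So for large $A$ we have $\delta s\ge8$, and the bound of Lemma \ref{lem:up} with $M=16k$ is less than $\delta s/2$.

Let $J,J'$ be independent random subsets of $[n]$, each containing every index independently with probability $\delta$. Call $J$ \emph{bad} if $\dist(E_{J^c})>L\sqrt s$. For each bad $J$, fix $f\in\mathcal B\cap E_{J^c}$ with $\sum_i|c_i(f)|^2=s$. By \eqref{eq:budget}, $\Psi(f)\le H$. By Chebyshev's inequality, $\sum_{i\in J'}|c_i(f)|^2\ge\delta s/2$ with conditional probability at least $1-4/(\delta s)\ge1/2$.

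On the other hand, $Z=J\cup J'$ has more than $16k$ elements with probability at most $1/16$. Given $Z$, its elements lie in $J$ independently with probability $1/(2-\delta)\ge1/2$, so Lemma \ref{lem:up} applies. Hence $\frac12\PP(J\text{ bad})\le\frac1{16}+\frac1{16}$. Since $\PP(|J|>k)\le1/2$, some $J$ with $|J|\le k$ is not bad.

For the splitting, take $Z=[n]$, let $J$ be a uniform $n/2$-element subset, and put $s=A\log n\log\log n$ and $H=\log(1+s)$. For large $A$ the bound of Lemma \ref{lem:up} is less than $s$. So with probability at least $7/8$, neither $J$ nor $J^c$ is bad.
\end{proof}

\section{Containers for affine subspaces}\label{sec:cont}

Let $G=\F^N$ and $2\le v=2^d\le|G|$. A \emph{$v$-flat} is an affine subspace with $v$ points, and $\cF(G,v)$ is the set of $v$-flats. The \emph{density} of a subset of a finite set is its relative cardinality. We use four elementary facts.
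\begin{itemize}
\item[(F1)] $|G|^2/v^2\le|\cF(G,v)|\le|G|^{2d}$.
\item[(F2)] A given flat of dimension $j$ lies in a proportion at most $(v/|G|)^{j+1}$ of the $v$-flats.
\item[(F3)] A $v$-flat has at most $\min\{v^{j+1},\,4\cdot2^{(d-j)(j+1)}\}$ subflats of dimension $j$.
\item[(F4)] A set $W\subset G$ of density $\rho$ contains a proportion at least $\rho^v-v/|G|$ of the $v$-flats.
\end{itemize}
The first three are standard counts. For (F4), choose $x,h_1,\dots,h_d\in G$ independently and uniformly. The mean density of $W\cap(W+h_1)$ is $\rho^2$. Iterating and using Jensen's inequality, we see that $x+\spn(h_1,\dots,h_d)\subset W$ with probability at least $\rho^v$. The $h_i$ are linearly dependent with probability at most $v/|G|$, and otherwise we obtain a uniform $v$-flat.

Write $W_p$ for the random subset of $W$ that keeps each point independently with probability $p$. Janson's inequality \cite[Theorem 2.14]{JLR} says that, for a nonempty family $\cH$ of $v$-element subsets of $W$,
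\begin{equation}\label{eq:janson}
\PP(W_p\text{ contains no member of }\cH)\le e^{-1/(2\Sigma)},\qquad
\Sigma=\EE\big[p^{-|V\cap V'|}\mathbf 1_{V\cap V'\ne\emptyset}\big],
\end{equation}
where $V,V'$ are independent and uniform in $\cH$.

The next lemma is an instance of the container method \cite{BMS,ST}. We need good dependence on $v$, so we give a full proof. It adapts the hard-core argument of Campos and Samotij \cite{CS}; see also \cite{ACDFM}.

\begin{lemma}\label{lem:cont}
Let $1\le a\le q$ be real numbers, and suppose that $\dim G\ge400vq$. Let $\cA\subset\cF(G,v)$ have density at most $2^{-4av}$. Call a subset of $G$ \emph{free} if every $v$-flat that it contains belongs to $\cA$. Then there are at most $2^{v^{-q}|G|}$ sets, called containers, each of density at most $2^{-a}$, such that every free set lies in a container.
\end{lemma}

\begin{proof}
Increasing $q$, we may assume that $N=400vq$. Put
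\[
p=v^{-40q}=|G|^{-d/(10v)},\qquad\eps=\frac1{40v^2}.
\]
Note that $v^2\le|G|^{1/10}$. Let $W\subset G$ have density greater than $2^{-a}$.

\emph{Step 1: $W_p$ is unlikely to be free.}
Call a $v$-flat \emph{good} if it is not in $\cA$. We have
\[
2^{-2av}-v/|G|-2^{-4av}\ge2^{-4av}\ge|G|^{-1/10}.
\]
So by (F4), every subset of $W$ of size at least $|W|/2$ contains at least $e_0:=|G|^{-1/10}|\cF(G,v)|$ good flats. By (F1), $e_0\ge|G|$.

Let $\cH$ be a maximal family of good flats in $W$ such that no point lies in more than $\lceil2ve_0/|W|\rceil$ members. Then $|\cH|\ge e_0$. Indeed, if at least half of the points of $W$ attain the degree bound, this follows by double counting. Otherwise, by maximality, $\cH$ contains all the good flats in the set of points that do not attain it.

Thus a uniform member of $\cH$ contains a given point with probability at most $4v/|W|$. By (F2), it contains a given flat of dimension $j$ with probability at most $|G|^{1/10}(v/|G|)^{j+1}$. For $1\le j\le d$ we have $2^j/j\le v/d$, and so $p^{-2^j}\le|G|^{j/10}$. By (F3),
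\[
\Sigma\le\frac{4v^2}{p|W|}+\sum_{j=1}^d|G|^{(j+1)/10}\Big(\frac{v^2}{|G|}\Big)^{j+1}
\le\frac{4v^2}{p|W|}+\sum_{j\ge1}|G|^{-4(j+1)/5}\le\frac{5v^2}{p|W|}.
\]
Put $Q(S)=\PP(S\cup W_p\text{ is free})$ for $S\subset W$. By \eqref{eq:janson}, $Q(S)\le e^{-4\eps p|W|}$.

\emph{Step 2: shrinking $W$.}
Given a free set $I\subset W$, choose $S\subset I$ that minimises $Q(S)(1-\eps)^{-|S|}$. Since $S$ is free, comparison with the empty set gives
\[
(1-p)^{|W|}\le Q(S)\le(1-\eps)^{|S|}.
\]
Hence $|S|\le2p|G|/\eps$. By minimality,
\[
I\subset W(S):=\{x\in W:Q(S\cup\{x\})\ge(1-\eps)Q(S)\}.
\]

We claim that $|W(S)|\le(1-\eps)|W|$. Write $\operatorname{Ent}F=\EE F\log F-\EE F\log\EE F$. We apply the tensorisation inequality $\operatorname{Ent}F\le\sum_x\EE\operatorname{Ent}_xF$ for product measures to the indicator $F$ of the event that $S\cup W_p$ is free. The left side is $Q(S)\log(1/Q(S))$. The entropy in coordinate $x$ is $(1-p)\log\frac1{1-p}$ when $x$ is pivotal, and zero otherwise. Also $Q(S)-Q(S\cup\{x\})=(1-p)\PP(x\text{ is pivotal})$. Therefore
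\[
4\eps p|W|\le\log\frac1{Q(S)}\le2p\sum_{x\in W}\Big(1-\frac{Q(S\cup\{x\})}{Q(S)}\Big)\le2p\big(\eps|W|+|W\setminus W(S)|\big),
\]
which proves the claim.

\emph{Step 3: iteration.}
Start with $W=G$ and repeat Step 2 until the density is at most $2^{-a}$. This takes at most $2a/\eps$ rounds. The final set is determined by the successive sets $S$, and each of them has at most $(|G|+1)^{2p|G|/\eps}$ possible values. So the binary logarithm of the number of containers is at most
\[
8aNp\,\eps^{-2}|G|\le2^{23}q^2v^{5-40q}|G|\le v^{-q}|G|.\qedhere
\]
\end{proof}

\section{Several group structures on one set}

Let $m,w,v$ be powers of two and $h$ an integer, with
\[
2\le m\le h,\qquad2^h\le w\le v .
\]
Put $q_T=7h/\log_2m$, $q_Y=10^4h$ and $q_X=10^8wh$. Let $T,Y,X$ be vector spaces over $\F$ with
\begin{equation}\label{eq:dims}
\dim T=\lceil400mq_T\rceil,\qquad\dim Y=400wq_Y,\qquad\dim X\ge400vq_X .
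\end{equation}
Write $\cF_T=\cF(T,m)$, $\cF_Y=\cF(Y,w)$ and $M=|X||Y||T|$. We have $\dim T\le3000h^2/\log_2m$. By (F1), $|\cF_T|\le2^{6000h^2}\le w^{6000h}$ and $|\cF_Y|\le w^{8\cdot10^6wh}$. It follows that
\begin{equation}\label{eq:three}
2^w|\cF_Y||\cF_T|\,v^{-q_X}\le2^{-7h},\qquad|\cF_T|\,w^{-q_Y}\le2^{-7h},\qquad m^{-q_T}=2^{-7h}.
\end{equation}

A \emph{box} is a product $V\times F\times P$ with $V\in\cF(X,v)$, $F\in\cF_Y$ and $P\in\cF_T$. Call $R\subset X\times Y\times T$ \emph{poor} if, for some colouring of $X$ with at most $2^w$ colours, $R$ contains no box whose side $V$ is monochromatic. A \emph{fibre} of $R$ is a set $\{t:(x,y,t)\in R\}$.

\begin{lemma}\label{lem:poor}
There is a family $\mathcal K$ of subsets of $X\times Y\times T$, with $\log_2|\mathcal K|\le2^{-5h}M$, such that every poor set lies in a member of $\mathcal K$. Moreover, for each $K\in\mathcal K$, all but a proportion $2^{-5h}$ of the fibres of $K$ have density at most $2^{-5h/m}$.
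\end{lemma}

\begin{proof}
We use Lemma \ref{lem:cont} in $X$, $Y$ and $T$, with $(a,q)$ equal to
\[
(156wh,\,q_X),\qquad(26h,\,q_Y),\qquad(5h/m,\,q_T)
\]
respectively. Fix in advance a family of containers for every admissible $\cA$. Let $R$ be poor.

\emph{Containers in $X$.}
For each $(F,P)$, the set $\{x:\{x\}\times F\times P\subset R\}$ is a union of $2^w$ sets that contain no $v$-flat. Taking $\cA=\emptyset$, we cover it by a union $X_{F,P}$ of $2^w$ containers. The density of $X_{F,P}$ is at most $2^{w-156wh}$.

\emph{Containers in $Y$.}
For each $(x,P)$, put $\cA_{x,P}=\{F:x\in X_{F,P}\}$. Every $w$-flat in the set $\{y:\{(x,y)\}\times P\subset R\}$ belongs to $\cA_{x,P}$. If $\cA_{x,P}$ has density at most $2^{-104wh}$, we cover that set by a container $Y_{x,P}$ of density at most $2^{-26h}$. Otherwise we put $Y_{x,P}=Y$. The mean density of the $\cA_{x,P}$ equals that of the $X_{F,P}$. So by Markov's inequality, the mean density of the $Y_{x,P}$ is at most
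\[
2^{-26h}+2^{w-52wh}\le2^{1-26h}.
\]

\emph{Containers in $T$.}
For each $(x,y)$, put $\cA_{x,y}=\{P:y\in Y_{x,P}\}$. Every $m$-flat in the fibre of $R$ over $(x,y)$ belongs to $\cA_{x,y}$. If $\cA_{x,y}$ has density at most $2^{-20h}$, we cover the fibre by a container $T_{x,y}$ of density at most $2^{-5h/m}$. Otherwise we put $T_{x,y}=T$. By Markov's inequality again, the second case occurs for a proportion at most $2^{1-6h}\le2^{-5h}$ of the pairs $(x,y)$.

Let $K\supset R$ be the set with fibres $T_{x,y}$, and let $\mathcal K$ consist of all sets obtained in this way. At each stage, the families $\cA$ are determined by the choices made at the previous stage. So by \eqref{eq:three},
\[
\log_2|\mathcal K|\le2^w|\cF_Y||\cF_T|v^{-q_X}|X|+|X||\cF_T|w^{-q_Y}|Y|+m^{-q_T}M\le3\cdot2^{-7h}M\le 2^{-5h}M.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:perm}
There are $m$ permutations $\pi_j$ of $X\times Y\times T$, of the form
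\[
\pi_j(x,y,t)=(x,y,\pi_{j,x,y}(t)),
\]
such that for every set $S$ of density at least $2^{-h}$, at least one of the sets $\pi_j(S)$ is not poor.
\end{proposition}

\begin{proof}
Choose all the permutations $\pi_{j,x,y}$ of $T$ independently and uniformly. Put $r=2^{-h-1}M$. This is an integer, and $m2^{-5h}M\le r$.

Fix $K_1,\dots,K_m\in\mathcal K$. Call $(x,y,t)$ \emph{regular} if, for every $j$, the fibre of $K_j$ over $(x,y)$ has density at most $2^{-5h/m}$. At most $r$ points are not regular. For a fixed set $S'$ of $r$ regular points,
\[
\PP\big(\pi_j(S')\subset K_j\text{ for all }j\big)\le(2^{-5h/m})^{mr}=2^{-5hr}.
\]
There are at most $(eM/r)^r\le2^{(h+3)r}$ choices of $S'$, and at most $2^r$ choices of $(K_j)$. Since $h+4<5h$, we can fix the permutations so that none of these events occurs. Then $|\bigcap_j\pi_j^{-1}(K_j)|<2r=2^{-h}M$ for all $K_1,\dots,K_m\in\mathcal K$. The proposition now follows from Lemma \ref{lem:poor}.
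\end{proof}

\section{Proof of Theorem \ref{thm:had}}\label{sec:had}

Let $n=2^N$ and $a=\lceil\log_2(1/\alpha)\rceil$. The powers of two $m=2^\ell\ge2$ and $v\ge w$ will be chosen at the end. Put
\[
h=(a+1)m,\qquad w=2^{10h}.
\]
Take $X,Y,T$ as in \eqref{eq:dims}. Take the permutations of Proposition \ref{prop:perm}, indexed now by $j\in\F^\ell$. Let
\[
U=U_1\oplus\dots\oplus U_\ell,\qquad\dim U_i=(a+1)2^{i-1},\qquad B=\prod_{i=1}^\ell(U_i\setminus\{0\}).
\]
Then $|B|\le|U|\le2^h$. Each space carries its standard dot product. For $b=(b_1,\dots,b_\ell)\in B$ and $u\in U$, put
\[
\langle b\rangle=\spn(b_1,\dots,b_\ell),\qquad j_b(u)=(b_1\cdot u,\dots,b_\ell\cdot u)\in\F^\ell .
\]

\paragraph{The system.}
The index set and the probability space are both $\Gamma=U\times X\times(Y\times T)^B$. The function with index $(\eta,x,(y_b,t_b)_{b\in B})$ takes, at the point $(u,\xi,(\zeta_b,\tau_b)_{b\in B})$, the value
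\begin{equation}\label{eq:system}
(-1)^{\eta\cdot u+x\cdot\xi}\prod_{b\in B}(-1)^{y_b\cdot\zeta_b+\pi_{j_b(u),x,y_b}(t_b)\cdot\tau_b}.
\end{equation}
For fixed $u$, distinct tuples $(x,(y_b,t_b)_b)$ give, up to sign, distinct characters in the remaining variables. If two indices differ only in $\eta$, the product of the two functions is a nontrivial character of $u$. So the system is orthonormal.

\paragraph{Choosing a direction.}
Let $I\subset\Gamma$ have density at least $2^{-a}$. Put $I_0=I$ and $\alpha_i=2\cdot2^{-(a+1)2^i}$, so that $\alpha_0=2^{-a}$. Suppose that $I_{i-1}$ has density $\rho\ge\alpha_{i-1}$. By Cauchy--Schwarz over the cosets of $U_i$, the mean density of $I_{i-1}\cap(I_{i-1}+b_i)$ over $b_i\in U_i$ is at least $\rho^2$. The term $b_i=0$ contributes $\rho/|U_i|=\rho\alpha_{i-1}/2\le\rho^2/2$. So for some $b_i\ne0$ this intersection, which we call $I_i$, has density at least $\rho^2/2\ge\alpha_i$.

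After $\ell$ steps we have $b\in B$ such that $I_\ell=\{\gamma:\gamma+\langle b\rangle\subset I\}$ has density at least $2^{-h}$. By averaging, we can fix $\eta$ and all the $(y_{b'},t_{b'})$ with $b'\ne b$ so that the corresponding section
\[
S=\{(x,y_b,t_b):(\eta,x,(y_{b'},t_{b'})_{b'\in B})\in I_\ell\}\subset X\times Y\times T
\]
has density at least $2^{-h}$.

\paragraph{Finding a concentrated function.}
Colour $x\in X$ by the list
\[
\big(\pi_{j',x,y_{b'}}(t_{b'})\big)_{j'\in\F^\ell,\ b'\ne b}.
\]
Since $m|B|\dim T\le3000h^32^h\le w$, there are at most $2^w$ colours. By Proposition \ref{prop:perm}, there are $j\in\F^\ell$ and a box $V\times F\times P\subset\pi_j(S)$ with $V$ monochromatic.

For $\sigma\in\F^\ell$ and $(x,y,t)\in S$, let $\varphi_{\sigma,x,y,t}$ be the function \eqref{eq:system} whose index has $U$-coordinate $\eta+\sum_i\sigma_ib_i$, $X$-coordinate $x$, $b$-coordinate $(y,t)$, and the other coordinates as fixed above. All these indices belong to $I$. Define
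\[
f=\sum_{\sigma\in\F^\ell}(-1)^{\sigma\cdot j}\sum_{(x,y,t)\in\pi_j^{-1}(V\times F\times P)}\varphi_{\sigma,x,y,t}\ \in E_I .
\]
The sum over $\sigma$ produces the factor $m\mathbf 1_{\{j_b(u)=j\}}$. On this event, the permutation in the $b$-factor of \eqref{eq:system} is $\pi_j$. The factors with $b'\ne b$ are the same in all the terms, because $V$ is monochromatic. Hence
\[
|f|=m\mathbf 1_{\{j_b(u)=j\}}\Big|\sum_{x\in V}(-1)^{x\cdot\xi}\Big|\,\Big|\sum_{y\in F}(-1)^{y\cdot\zeta_b}\Big|\,\Big|\sum_{t\in P}(-1)^{t\cdot\tau_b}\Big| .
\]
The four factors are independent. They equal $m,v,w,m$ with probabilities $1/m,1/v,1/w,1/m$ respectively, and vanish otherwise. Therefore $\|f\|_1=1$ and $\|f\|_2^2=m^2vw$.

\paragraph{Choosing the parameters.}
We have $\dim U+|B|(\dim Y+\dim T)\le Cvwh$, and $\dim X$ may be any integer that is at least $400vq_X$. So there is an absolute constant $C_1$ such that we can arrange $\dim\Gamma=N$ whenever $N\ge C_1vwh$.

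Let $m$ be the largest power of two for which $w=2^{10(a+1)m}\le N^{1/3}$. Let $v$ be the largest power of two with $C_1vwh\le N$. If $N$ is large in terms of $\alpha$, then $m\ge2$ and $v\ge w$. Also $m\ge\log_2N/(60(a+1))$. Thus
\[
\dist(E_I)^2\ge m^2vw\ge\frac{m^2N}{2C_1h}=\frac{mN}{2C_1(a+1)}\ge\frac{cN\log N}{(a+1)^2}.
\]
This proves Theorem \ref{thm:had}.\qed

\section{The lower bound for all parameters}\label{sec:all}

Write $D(n,k)=D(n,k,1)$. We record four simple properties.
\begin{enumerate}
\item[(i)] $D(n,k,L)\ge L\,D(n,k)$. Give the original space mass $L^{-2}$ inside a larger one, multiply the functions by $L$, and extend them by zero. This preserves $L_2$ norms and divides $L_1$ norms by $L$.
\item[(ii)] $D(n,k)$ is nonincreasing in $k$. It is nondecreasing in $n$, since we can adjoin independent random signs to a system.
\item[(iii)] $D(rn,rk)\ge D(n,k)$ for every integer $r\ge1$. Tensor the system with $r$ independent random signs. One of the $r$ copies loses at most $k$ functions.
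\item[(iv)] $D(rn,k)\ge\sqrt r\,D(n,k)$ if $r$ is a power of two. Tensor the system with the Walsh system of size $r$. For at least $n-k$ indices $i$, all the products involving $\varphi_i$ survive. A function in the span of these $\varphi_i$ can be tensored with the indicator of a point, which multiplies its $L_2/L_1$ ratio by $\sqrt r$.
\end{enumerate}
For large $k$, take a power of two $n_0\in(k/4,k/2]$ and put $r=\lceil4k/(3n_0)\rceil$. Then $rn_0\le2k$, so (ii) and (iii) give $D(2k,k)\ge D(n_0,3n_0/4)$. We bound this by Theorem \ref{thm:had} with $\alpha=1/4$. For bounded $k$ we use $D(2k,k)\ge1$. Now (ii) and (iv) give
\begin{equation}\label{eq:largek}
D(n,k)^2\ge c\,\frac nk\log(ek)\log\log(16k)\qquad(1\le k\le n/2).
\end{equation}

When $n/k$ is large we use a second, simpler construction. It turns an obstruction for random subsets of the Walsh system, of the kind found in \cite{BLLMR}, into an obstruction for all subsets.

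\begin{proposition}\label{prop:small}
Let $t,d,N,k$ be positive integers with $8\le t\le2^{d/2}$, $N\ge t+5d$ and $k\le td2^t/32$. Then $D(2^N,k)^2\ge2^{N-t}$.
\end{proposition}

\begin{proof}
Let $G=\F^{t+d}$, $v=2^d\ge64$, $\delta=td/(16v)\le1/16$ and $p=1-\delta\ge2^{-2\delta}$. We apply \eqref{eq:janson} to $\cH=\cF(G,v)$. A nonempty intersection of two $v$-flats has dimension $d-i$ with $0\le i\le\min(t,d)$. By (F2) and (F3),
\[
\Sigma\le\sum_{i=0}^{\min(t,d)}4\cdot2^{-(t-i)(d-i+1)}\,2^{td2^{-i}/8}.
\]
If $i\le\min(t,d)/2$, then $(t-i)(d-i)\ge td/4$. Otherwise $t2^{-i}\le2$. In both cases $td2^{-i}/8\le(t-i)(d-i)+d$. Hence $\Sigma\le8v^22^{-t}$.

Call a subset of $G$ \emph{blocking} if it meets every $v$-flat. We have shown that $G\setminus G_p$ is blocking with probability at most $e^{-\gamma}$, where $\gamma=2^t/(16v^2)\ge16/v^2$. Its expected size is $\delta|G|\ge2k$. By Chernoff's inequality, it has at least $k$ points with probability at least $1-e^{-\delta|G|/8}\ge1-v^{-16}$. By monotonicity, a uniform $k$-element set is blocking with probability at most
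\[
e^{-\gamma}/(1-v^{-16})\le e^{-\gamma/2}.
\]

Let $U=\F^{N-t-d}$, so that $|U|\ge v^4$. Choose independent uniform permutations $\pi_u$ of $G$, for $u\in U$. Since $2^{|G|}e^{-\gamma|U|/2}<1$, we can fix them so that for every $J\subset G$ with $|J|\le k$, some $\pi_u(J)$ is not blocking. The functions
\[
\varphi_{\eta,x}(u,\xi)=(-1)^{\eta\cdot u+\pi_u(x)\cdot\xi}\qquad(\eta\in U,\ x\in G)
\]
are orthonormal on $U\times G$. Delete at most $k$ of them, and let $J$ be the projection of the deleted indices to $G$. Choose $u_0$ and a $v$-flat $V$ disjoint from $\pi_{u_0}(J)$. The function
\[
\sum_{\eta\in U}(-1)^{\eta\cdot u_0}\sum_{x\in\pi_{u_0}^{-1}(V)}\varphi_{\eta,x}=|U|\,\mathbf 1_{\{u=u_0\}}\sum_{x\in V}(-1)^{x\cdot\xi}
\]
uses no deleted index. Its $L_1$ norm is $1$, and its squared $L_2$ norm is $|U|v=2^{N-t}$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm:main}]
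By (i), we may take $L=1$. Put $z=\log_2(n/k)\ge1$ and $y=\log\log(16k)\ge1$, so that $\Lambda\asymp z+y$. Let $C_2$ be a large absolute constant. If $z\le C_2y$, then \eqref{eq:largek} gives the result.

Otherwise put $d=\lfloor z/10\rfloor$, so that $d\asymp\Lambda$. Let $t\ge8$ be the least integer with $td2^t\ge32k$. Then $t\le8+\log_2k$. For large $C_2$ this implies $t\le2^{d/2}$ and $t+5d\le\lfloor\log_2n\rfloor$. Proposition \ref{prop:small} and (ii) give $D(n,k)^2\ge n/2^{t+1}$.

If $t=8$, this suffices, because $(n/k)\Lambda\log(1+k/\Lambda)\le n$. If $t>8$, minimality gives $32k\le td2^t\le72k$. So $t\ge c\log(1+k/d)$, and
\[
D(n,k)^2\ge\frac{ntd}{144k}\ge c\,\frac nk\,\Lambda\log\Big(1+\frac k\Lambda\Big).
\]
Finally, $D_{\rm split}(n,L)\ge D(n,n/2,L)\ge cL\sqrt{\log n\log\log n}$.
\end{proof}

\end{document}
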